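\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BN}{\mathbb N}
\nc{\BZ}{\mathbb Z}\nc{\BK}{\mathbb K}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\cD}{\mathcal D}
\nc{\CF}{\mathcal F}\nc{\CO}{\mathcal O}\nc{\CP}{\mathcal P}
\nc{\CT}{\mathcal T}\nc{\CU}{\mathcal U}\nc{\CV}{\mathcal V}
\nc{\CX}{\mathcal X}\nc{\CZ}{\mathcal Z}
\nc{\bC}{\mathbf C}\nc{\bX}{\mathbf X}\nc{\bk}{\mathbf k}
\nc{\fL}{\mathfrak L}\nc{\fS}{\mathfrak S}\nc{\sJ}{\mathsf J}
\nc{\Bun}{\on{Bun}}\nc{\Sym}{\on{Sym}}\nc{\Ad}{\on{Ad}}
\nc{\ch}{\on{ch}}\nc{\Li}{\on{Li}}\nc{\Jet}{\on{Jet}}
\nc{\al}{\alpha}\nc{\cha}{\check\alpha}\nc{\eps}{\varepsilon}
\nc{\la}{\langle}\nc{\ra}{\rangle}\nc{\Fi}{F^{\mathrm{inst}}}
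\nc{\hT}{\widehat T}\nc{\hX}{\widehat X}\nc{\hY}{\widehat Y}\nc{\hW}{\widehat W}

\begin{document}

\title{Five-dimensional Nekrasov conjecture via affine difference Toda lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the five-dimensional ($K$-theoretic) Nekrasov conjecture for pure gauge theory with an arbitrary simple group $G$. We show that the generating function of the characters of the affine zastava spaces satisfies a non-stationary difference equation. At the critical level this equation gives rise to a periodic difference Toda lattice. The general fiber of its classical limit is birational to a principally polarized abelian variety, whose period matrix is the Hessian of the prepotential obtained by instanton counting. In particular, we identify the Seiberg-Witten integrable system of every non-simply laced group, including $F_4$ and $G_2$. This solves a problem posed by Brini and Osuga.
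\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a simple simply connected complex group of rank $r$, and let $\Bun^d$ be the moduli space of framed $G$-bundles on the plane with second Chern class $d$. It is acted upon by a maximal torus $T\subset G$ and by two dilations $q=e^{\eps_1}$, $\kappa=e^{\eps_2}$ of the plane. The series of characters
$$Z=\sum_{d\geq0}\Lambda^d\ch\BC[\Bun^d]$$
is the instanton partition function of five-dimensional pure gauge theory compactified on a circle. Nekrasov's conjecture \cite{n1}, \cite{n2} predicts that the limit $\Fi=\lim_{\eps_1,\eps_2\to0}\eps_1\eps_2\log Z$ exists, and that it is the instanton part of the Seiberg-Witten prepotential of a relativistic periodic Toda lattice.

The four-dimensional version of the conjecture was proved for all $G$ by A.~Braverman and P.~Etingof \cite{be}. They used the differential equation found in \cite{b} for a parabolic analogue of $Z$. In \cite{bf1} A.~Braverman and M.~Finkelberg began to carry this method over to $K$-theory, for $G=SL_n$. They left three problems open: to find an equation for the parabolic function $\mathfrak J_{\mathrm{aff}}$, to deduce the asymptotics from it, and to treat other groups.

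\subsection{}
Our purpose is to prove the conjecture for all $G$. If $G$ is not simply laced, one has to find the integrable system first. The natural candidate is the relativistic Toda lattice of the Langlands dual twisted loop group, but A.~Brini and K.~Osuga \cite{bo} found that it gives a wrong answer already in the perturbative term. They posed the problem of identifying the correct system and, for the exceptional groups, its Seiberg-Witten geometry.

We write down an explicit operator $\CT$, a product of $q$-exponentials and Gaussians, which fixes the parabolic function (Theorem~\ref{equation}). We prove that $\Fi$ exists, and that at $\kappa=1$ the operator $\CT$ commutes with $r$ commuting finite difference operators $H_1,\ldots,H_r$ (Theorem~\ref{quantum}). Our main result, Theorem~\ref{main}, concerns their classical limit. For small $\Lambda$ the general level set of $H_1,\ldots,H_r$ is birational to a principally polarized abelian variety. If $\log a$, $a\in T$, is the vector of $A$-periods of the Liouville form, then the period matrix of this variety is $-\frac1{2\pi\sqrt{-1}}$ times the Hessian, with respect to $\log a$, of
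\begin{equation}\label{prepotential}
F=-\tfrac12(\log a,\log a)\log\Lambda-\sum_{\al}\Li_3(a^\al)+\Fi(a,\Lambda),
\end{equation}
where $\al$ runs over the roots of $G$. In other words, $F$ is the Seiberg-Witten prepotential of the system.

\subsection{}
For $SL_n$ the conjecture is a theorem of Nekrasov-Okounkov \cite{no} and of G\"ottsche, Nakajima and Yoshioka \cite{ny}, \cite{gny}. In this case $\CT$ is a form of the non-stationary Toda operator of J.~Shiraishi \cite{sh}; its equation and the stationary limit are treated in \cite{dk2}. For the other classical groups, curves and integrable systems have been obtained by physical arguments, see \cite{bi}, \cite{ll} and the references in \cite{bo}. We know of no published proof outside type $A$.

For simply laced finite root systems the analogue of Theorem~\ref{equation} is the fermionic recursion of \cite{ff}, proved for zastava spaces in \cite{bf2}, where the affine case was conjectured. For finite root systems of classical type, operators of the same shape as $\CT$ occur in \cite{dk1} as the time translations of quantum $Q$-systems. Our computation of characters is a version of the monopole formula \cite{cf}, and the reduction to codimension one follows \cite{bfn}, \cite{nw}. The relation between the limit $\kappa\to1$ and a quantum integrable system is the one of \cite{be}, \cite{ns}.

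\subsection{}
Section~\ref{geometry} contains all the geometry of moduli spaces that we need. In Section~\ref{critical} we construct the Hamiltonians. We conjugate a $W$-invariant function by the operator which diagonalizes $\CT$, and correct the function order by order in $\Lambda$ so that the poles cancel. In Section~\ref{classical} we compute the periods, using neither a Lax matrix nor a spectral curve. We continue the action-angle variables across the walls of an alcove and obtain an action of the affine Weyl group on them. For $\kappa\ne1$ this action is given by an elementary formula. As $\kappa\to1$ its translations become the periods, and the Hessian of $\Fi$ appears as a limit of difference quotients.

\section{Uhlenbeck spaces and a difference equation}\label{geometry}

\subsection{}
We fix a Borel subgroup $B\supset T$. Let $W$ be the Weyl group, $R\supset R_+$ the roots and the positive roots, $\theta$ the highest root, $X$ the weight lattice and $Y$ the coroot lattice. We set $\hX=X\oplus\BZ\delta$ and $\hY=Y\oplus\BZ c$, where $\delta$ and $c$ pair trivially with everything. The $Y$-component of $\beta\in\hY$ is denoted by $\bar\beta$. The simple affine roots and coroots are $\al_i,\cha_i$, $i\in I=\{0,\ldots,r\}$, with $\al_0=\delta-\theta$ and $\cha_0=c-\check\theta$. We write $\beta\geq0$ if $\beta=\sum n_i\cha_i$ with $n_i\in\BN$, and then $|\beta|=\sum n_i$.

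The invariant form on $\hY$ has kernel $\BZ c$ and is normalized by $(\check\theta,\check\theta)=2$. We put $m_i=(\cha_i,\cha_i)/2$ and $m=\max m_i$, so that $m_i\in\{1,m\}$. The embedding $\hY\to\hX$, $\beta\mapsto\beta^*$, given by $\cha_i^*=m_i\al_i$, satisfies $c^*=\delta$ and $\la\beta^*,\nu\ra=(\beta,\nu)$.

Let $\hT=T\times\BC^*$ be the torus with character lattice $\hX$. For $t\in\hT$ we write $\kappa=t^\delta$. For $q\in\BC^*$ we write $q^\beta=\bar\beta(q)\in T$, and we set
\begin{equation}\label{gamma}
\gamma_\beta(t)=q^{(\beta,\beta)/2}t^{\beta^*},\qquad\text{so that}\qquad
\gamma_{\beta+\nu}(t)=\gamma_\beta(t)\gamma_\nu(tq^\beta).
\end{equation}

\subsection{}
Let $\bC,\bX$ be projective lines with coordinates $z,x$. Then $\Bun^d$ classifies the $G$-bundles on $\bC\times\bX$ with second Chern class $d$, trivialized along the lines $z=\infty$ and $x=\infty$. It is smooth. It is an open subset, with complement of codimension at least 2, of the affine Uhlenbeck space $\CU^d=\bigsqcup_n\Bun^{d-n}\times\Sym^n\BA^2$, see \cite{bfg}. Thus $\BC[\Bun^d]$ is the normalization of $\BC[\CU^d]$.

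The torus $\hT\times\BC^*$ acts on these spaces, with $z,x$ of weights $q,\kappa$. The character $Z_d$ of $\BC[\Bun^d]$ is a rational function. It is $W$-invariant and symmetric in $q,\kappa$.

\subsection{}\label{facts}
For $\beta=\bar\beta+dc\geq0$ let $\CP^\beta$ be the space of bundles $\CF\in\Bun^d$ with a $B$-structure of degree $\bar\beta$ along $\bC\times0$, based at $z=\infty$. Equivalently, $\CP^\beta$ is the space of based maps of degree $\beta$ from $\bC$ to the Kashiwara flag scheme of the affine Lie algebra. Our convention is that the coordinates on the big cell of this scheme have weights $t^\al$, where $\al$ is a positive affine root. We need the following facts. For (a)--(c) see \cite{bfg}, Sections 2, 9, 10, 15, and the summary in \cite{bfk}, 4.1.

(a) $\CP^\beta$ is smooth of dimension $2|\beta|$. It is open and dense in an affine variety, the affine zastava space (or flag Uhlenbeck space)
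$$\CZ^\beta=\bigsqcup_{\beta'+\beta''+nc=\beta}\CP^{\beta'}\times\BA^{\beta''}\times\Sym^n(\BA^1\times\BC^*),$$
where $\BA^\beta$ is the space of $I$-colored effective divisors of degree $\beta$ on $\bC-\infty$. The forgetful map extends to $\CZ^\beta\to\CU^d$. Its fiber over $\CF\in\Bun^d$ consists of the based generalized $B$-structures of degree $\bar\beta$ on $\CF|_{\bC\times0}$.

(b) There is a map $\CZ^\beta\to\BA^\beta$ with the factorization property: over sums of disjoint divisors, $\CZ^{\beta'+\beta''}$ is \'etale locally $\CZ^{\beta'}\times\CZ^{\beta''}$. The fibers of $\CP^\beta\to\BA^\beta$ have dimension $|\beta|$.

(c) Write $\beta=\sum_{s\in\Sigma}\cha_s$ for an $I$-colored set $\Sigma$, and let $w_s$ be the points of the divisor. Suppose they are distinct. The coordinate of weight $t^{\al_s}$ of a based map has a simple pole at $w_s$, and we denote its residue by $y_s$. Off the diagonals, $(w_s,y_s)_{s\in\Sigma}$ identify $\CZ^\beta$ \'etale locally with a product of planes, and $\CP^\beta$ is given by $\prod y_s\ne0$. The weights of $w_s,y_s$ are $q$ and $qt^{\al_s}$.

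(d) If $\beta=2\cha_i$, then $\CZ^\beta=\BA^4$ with coordinates $w_1+w_2$, $w_1w_2$, $y_1+y_2$, $w_1y_1+w_2y_2$. If $\beta=\cha_i+\cha_j$, $i\ne j$, then $\BC[\CP^\beta]$ is spanned over $\BC[w_1,w_2]$ by
$$y_1^ky_2^l(w_1-w_2)^{(\cha_i,\cha_j)\min(k/m_i,\,l/m_j)},\qquad k,l\in\BZ.$$
See \cite{bdf}, Section 5, and \cite{nw}, Section 3 and Appendix A; for $\widehat{\mathfrak{sl}}_2$ see \cite{fr}, Section 2.

Let $\CA^\beta$ be the normalization of $\BC[\CZ^\beta]$, and let $J_\beta$ be its character. We introduce variables $Q_i=Q^{\cha_i}$ and set
$$J=\sum_{\beta\geq0}J_\beta Q^\beta,\qquad\Lambda=Q^c.$$
For $G=SL_n$ this is, by \cite{bf2}, the function $\mathfrak J_{\mathrm{aff}}$ of \cite{bf1} without its exponential prefactor.

\subsection{}\label{operators}
Let $\BK$ be the field of rational functions of $t,q$. We consider the following $\BK$-linear operators on $\BK[[Q]]$: multiplication by $Q_i$, and
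$$P^\lambda:\ Q^\beta\mapsto t^\lambda q^{\la\lambda,\beta\ra}Q^\beta\quad(\lambda\in\hX),\qquad
\gamma:\ Q^\beta\mapsto\gamma_\beta Q^\beta.$$
Fractional powers of $t,q$ are adjoined when needed. Put $e(u)=\sum_nu^n/(q)_n$, where $(q)_n=(1-q)\cdots(1-q^n)$. Let $E_0=\prod_{i\in I}e(Q_i)$, and $E_l=\prod_{m_i>1}e(Q_i)$ for $0<l<m$. We define
\begin{equation}\label{T}
\CT=E_0\,\gamma^{1/m}E_1\,\gamma^{1/m}\cdots E_{m-1}\,\gamma^{1/m}
=\Big(\prod_{i\in I,\ 0\leq k<m_i}e(X_{i,k})\Big)\gamma .
\end{equation}
Here $X_{i,k}=\gamma^{k/m_i}Q_i\gamma^{-k/m_i}=q^kQ_iP^{k\al_i}$, and the factors are ordered so that $k/m_i$ increases from left to right. Factors with equal $k/m_i$ commute.

\begin{thm}\label{equation}
$\CT J=J$.
\end{thm}

\subsection{}
We will compute $J_\beta$ by finding the leading terms of the elements of $\CA^\beta$. Order $\Sigma$ so that each color forms an interval, and order the monomials $y^\lambda$, $\lambda\in\BN^\Sigma$, lexicographically. Let $\fS$ be the group of color preserving permutations of $\Sigma$, and $\fS_\lambda$ the stabilizer of $\lambda$. Call $\lambda$ dominant if it is nonincreasing on each color. Set
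$$e_\lambda=y^\lambda\prod_{s<s'}(w_s-w_{s'})^{(\cha_s,\cha_{s'})\min(\lambda_s/m_s,\,\lambda_{s'}/m_{s'})}.$$
We write $e_A$ if $\lambda$ is the characteristic function of a subset $A\subset\Sigma$.

\begin{lem}\label{leading}
The leading terms of the elements of $\CA^\beta$ are exactly the products $ge_\lambda$, where $\lambda$ is dominant and $g\in\BC[w]^{\fS_\lambda}$.
\end{lem}

\begin{proof}
By \ref{facts}(a),(b), a prime divisor of the normalization of $\CZ^\beta$ either dominates $\BA^\beta$, or meets $\CP^\beta$ and dominates a hypersurface in $\BA^\beta$. So by (c),(d) the ring $\CA^\beta$ consists of the $\fS$-invariant polynomials in $y$, with coefficients rational in $w$ and regular off the diagonals, which satisfy the following condition at the generic point of each diagonal $w_s=w_{s'}$.

(i) If $s,s'$ have different colors, the coefficient of each $y^\lambda$ has at most the pole of $e_\lambda$.

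(ii) If $s,s'$ have the same color, the function is a polynomial with regular coefficients in $y_s+y_{s'}$, $(w_s-w_{s'})y_s$ and the remaining $y$'s.

Let $y^\lambda$ be the leading monomial of $f\in\CA^\beta$. By symmetry $\lambda$ is dominant. Take $s<s'$ of the same color, and keep only the terms of $f$ which have the same total degree as $y^\lambda$ and the same exponents outside $s,s'$. Their sum satisfies (ii), and by symmetry it is divisible by $(y_sy_{s'})^{\lambda_{s'}}$. Now $(w_s-w_{s'})y_s$ and $(w_s-w_{s'})y_{s'}$ are primitive linear forms in the generators listed in (ii). By the Gauss lemma the coefficients of the sum are divisible by $(w_s-w_{s'})^{2\lambda_{s'}}$. Together with (i) this shows that the leading term has the required form.

Conversely, consider the functions
$$\Theta=\sum_{A_0}g_0(w_{A_0})e_{A_0}\prod_{l=1}^m\Big(\sum_{A_l}g_l(w_{A_l})e_{A_l}\prod_{s\in A_l,\ s'\in A_0}(w_s-w_{s'})^{\la\al_s,\cha_{s'}\ra}\Big).$$
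Here $A_0$ runs over an $\fS$-orbit of subsets of $\{s:m_s=1\}$, each $A_l$ with $l>0$ runs over an $\fS$-orbit of subsets of $\{s:m_s>1\}$, and the $g_l$ are polynomials symmetric in each color. Every term of the expanded expression satisfies (i). Indeed, if $m_s=m_{s'}$, this holds for each factor. If $m_s>m_{s'}$, a pole occurs only when $s'\in A_0$. If moreover $s$ lies in $k\leq m$ of the sets $A_l$, the exponent of $w_s-w_{s'}$ is $(\cha_s,\cha_{s'})k/m$, as allowed.

To check (ii), consider a sum over subsets of the relevant type. A subset containing both $s$ and $s'$ contributes a regular multiple of $(w_s-w_{s'})^2y_sy_{s'}$. The subsets containing exactly one of them come in pairs, which contribute $g(w_s,w_{s'})y_s+g(w_{s'},w_s)y_{s'}$ with $g$ regular. Hence $\Theta\in\CA^\beta$.

Given a dominant $\lambda$ and $n\geq1$, take the orbits of
$$A_0=\{s:m_s=1,\ \lambda_s\geq n\},\qquad A_l=\{s:m_s>1,\ \lambda_s\geq(n-1)m+l\}.$$
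The product over $n$ of the corresponding functions $\Theta$ has leading term $\pm e_\lambda$ times the product of all the $g_l(w_{A_l})$. These products span $\BC[w]^{\fS_\lambda}$ over $\BC[w]^\fS$.
\end{proof}

\subsection{}
We finish the proof of Theorem~\ref{equation}. To a dominant $\lambda$ we assign the sequence $\beta_l=\sum_{\lambda_s/m_s\geq l/m}\cha_s$, $l\geq0$. This is a bijection onto the set of eventually vanishing sequences $\beta=\beta_0\geq\beta_1\geq\ldots$ such that, for $m\nmid l$, the difference $\beta_l-\beta_{l+1}$ involves only the $\cha_i$ with $m_i>1$. The weight of $e_\lambda$ is $\prod_{l\geq1}\gamma_{\beta_l}^{1/m}$. Put $(q)_{\sum n_i\cha_i}=\prod(q)_{n_i}$. Lemma~\ref{leading} gives
\begin{equation}\label{fermionic}
J_\beta=\sum_{(\beta_l)}\ \prod_{l\geq0}\frac{\gamma_{\beta_{l+1}}^{1/m}}{(q)_{\beta_l-\beta_{l+1}}}.
\end{equation}
Separating the first $m$ factors we get $J=\CT J$. \qed

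\medskip

We need two more geometric facts: the location of the poles, and the relation between $J$ and $Z$.

\begin{lem}\label{poles}
a) The poles of $J_\beta$ lie on the hypersurfaces $q^n=1$, $\kappa^n=1$, $q^nt^\al=1$, where $n>0$ and $\al$ is a positive affine root.

b) A component of the polar divisor of $Z_d$ which contains $\{q=\kappa=1\}$ is either $\{q=1\}$ or $\{\kappa=1\}$.
\end{lem}

\begin{proof}
The characters in question are regular at every torus element $g$ with finitely many fixed points. Indeed, choose generators of the ring which are weight vectors. Those whose weight is $\ne1$ at $g$ cut out the fixed locus. So their Koszul homology is finite-dimensional, and the character times the product of the corresponding factors $(1-\text{weight})$ is a Laurent polynomial.

a) Let $g$ lie on none of the hypersurfaces. The coefficient of $z^{-n}$ in a coordinate of a based map has weight $q^nt^\al$, so a based map fixed by $g$ is constant. By \ref{facts}(a), $g$ has only one fixed point in $\CZ^\beta$.

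b) Such a component is a subtorus $T\times T'$ with $T'\subset(\BC^*)^2$ one-dimensional. A framed $T$-bundle is trivial, so $(\CU^d)^T=\Sym^d\BA^2$. Here a general element of $T'$ has only one fixed point, unless $q$ or $\kappa$ is trivial on $T'$.
\end{proof}

\begin{prop}\label{limit}
Fix $d$ and $N$. For all sufficiently dominant $\bar\beta$ we have
$$J_{\bar\beta+dc}\equiv Z_d\prod_{n\geq1}\Big((1-q^n)^{-r}\prod_{\al\in R_+}(1-q^nt^\al)^{-1}\Big)\pmod{q^{N+1}}.$$
\end{prop}

\begin{proof}
We adapt the use of jets in \cite{bf2}, Section 2. Let $\beta=\bar\beta+dc$, and let $\Jet$ be the affine space of based $N$-jets at $z=\infty$ of maps $\bC\to G/[B,B]$. The character of $\BC[\Jet]$ is the above product taken over $n\leq N$.

The framing of $\CF$ along $x=\infty$ extends uniquely to a trivialization near the line $z=\infty$. The $T$-bundle induced from a based $B$-structure is canonically trivialized on $\bC-0$. Thus we get an equivariant map $j:\CP^\beta\to\Bun^d\times\Jet$. The unipotent component of the jet consists of Taylor coefficients of the based map, and its $T$-component is $\prod_s(1-w_s/z)^{\cha_s}$. So $j$ extends to $\CZ^\beta\to\CU^d\times\Jet$, and gives
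$$j^*:\ \BC[\Bun^d]\otimes\BC[\Jet]\to\CA^\beta.$$
We have to prove that $j^*$ is bijective in $q$-degrees $\leq N$.

We claim that, for a given $\CF$ and all sufficiently dominant $\bar\beta$, the map $j$ is smooth at some point $(\CF,\CF_B)$. The obstruction lies in $H^1(\bC,(\mathfrak g/[\mathfrak b,\mathfrak b])_{\CF_B}(-N-1))$, which is dual to $H^0(\bC,\mathfrak b_{\CF_B}(N-1))$. Trivialize $\CF|_{\bC\times0}$ over $\bC-0$ compatibly with the framing. Then a based map $\bC\to G/B$ defines a $B$-structure. If its jet of a suitable order at $0$ is generic, the degrees of the map and of the $B$-structure differ by a constant. If its values at sufficiently many other points are generic, no nonzero element of the finite-dimensional space $H^0(\bC,\mathfrak g_\CF(N-1))$ lies in $\mathfrak b_{\CF_B}(N-1)$, because the Borel subalgebras have zero intersection. In a sufficiently dominant degree both conditions can be met, since the corresponding evaluation map on the space of based maps is smooth. This proves the claim. In particular $j^*$ is injective, and by (\ref{fermionic}) the $q$-degrees in $\BC[\Bun^d]$ are nonnegative.

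Let $\Bun^d_\circ$ consist of the bundles trivial on $\bC\times0$. It is the nonvanishing locus of a function of $q$-degree $0$, namely the constant term of the polynomial whose roots are the jumping lines $\bC\times x$. So the $q$-degrees in $\BC[\Bun^d_\circ]$ are nonnegative as well. The preimage of $\Bun^d_\circ$ in $\CZ^\beta$ is its product with the zastava space of $G$ of degree $\bar\beta$. The latter is normal (\cite{bf2}, Theorem 1.2). Its coordinate ring is generated by the coefficients of the Pl\"ucker polynomials, and those of $q$-degree $\leq N$ are functions of the $N$-jet at $\infty$. The change of trivialization near $z=\infty$ is an automorphism of $\Bun^d_\circ\times\Jet$. Hence any $f\in\CA^\beta$ of $q$-degree $\leq N$ equals $j^*f'$ for a regular function $f'$ on $\Bun^d_\circ\times\Jet$.

Finally, apply the claim to one bundle in each component of $\Bun^d-\Bun^d_\circ$. Regularity descends along smooth maps, so $f'$ has no poles on $\Bun^d\times\Jet$.
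\end{proof}

\section{Critical level and commuting Hamiltonians}\label{critical}

\subsection{}
Let $\CO\subset\BK$ be the local ring of the subvariety $\{q=\kappa=1\}$, and let $\bk\subset\BC(q)$ be the local ring of $q=1$. Let $\chi_1,\ldots,\chi_r$ be the characters of the fundamental representations of $G$, and let $\Pi_k$ be the Newton polytope of $\chi_k$. Limits of series in $Q$ or $\Lambda$ are taken coefficientwise.

\begin{thm}\label{quantum}
a) The coefficients of $(1-q)(1-\kappa)\log Z$ lie in $\CO$. In particular, the limit $\Fi=\lim\eps_1\eps_2\log Z\in\BC(T)^W[[\Lambda]]$ exists. The limit $\Psi=\lim_{\kappa\to1}J/Z$ exists too.

b) At $\kappa=1$ there are pairwise commuting operators $H_1,\ldots,H_r$ which commute with $\CT$ and have $\Psi$ as a joint eigenfunction, with eigenvalues depending only on $t,q,\Lambda$. The operator $H_k$ is a finite $\bk$-linear combination of monomials $Q^\beta P^\lambda$ with $\beta\geq0$, $\lambda\in X\cap\Pi_k$, and it equals $\chi_k(P)$ at $Q=0$.
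\end{thm}

\subsection{}\label{normal}
Let $\cD$ be the algebra of operators $\sum_{\beta\geq0}Q^\beta f_\beta(P)$, $f_\beta\in\BK$. We have $f(P)Q^\beta=Q^\beta f(Pq^\beta)$ and $\gamma Q^\beta\gamma^{-1}=Q^\beta\gamma_\beta(P)$, and $\Lambda$ is central in $\cD$. Put $\sJ=\sum Q^\beta J_\beta(P)$. Theorem~\ref{equation} says that
\begin{equation}\label{intertwine}
\CT\sJ=\sJ\gamma .
\end{equation}
This equation has only one solution with constant term $1$, since $\gamma_\beta\ne1$ for $\beta\ne0$.

The operators without constant term and with coefficients in $(1-q)^{-1}\CO$ form a pronilpotent Lie algebra $\fL$. Conjugation by $\exp\fL$ preserves the operators with coefficients in $\CO$. Since $\log e(u)=\sum_{n>0}u^n/n(1-q^n)$, we have $\CT\gamma^{-1}\in\exp\fL$. If $\bar\beta\ne0$, then $1-\gamma_\beta$ is a unit in $\CO$. So we can remove the terms with $\bar\beta\ne0$ from $\log(\CT\gamma^{-1})$ by successive conjugations of $\CT$, in the order of increasing $|\beta|$. We obtain $V\in\exp\fL$ and $h=\sum_{d>0}\Lambda^dh_d(P)\in\fL$ such that
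\begin{equation}\label{V}
\CT V=Ve^h\gamma,\qquad\sJ=Ve^S,\qquad\text{where}\quad S=\sum_{d>0}\frac{\Lambda^dh_d}{1-\kappa^d}.
\end{equation}
The second equality holds because $Ve^S$ solves (\ref{intertwine}).

\subsection{}
We prove Theorem~\ref{quantum}(a). Let $J^0=\sum_dJ_{dc}\Lambda^d$. By (\ref{V}), $e^{-S}J$ is regular along $\kappa=1$. Hence so are $J/J^0$ and $\log J^0-S$.

Put $J'=E_0^{-1}J$. By (\ref{fermionic}), $J'_\beta$ has order at least $(\beta,\beta)/2m$ in $q$. So the substitution $Q_0=\Lambda$, $Q_1=\ldots=Q_r=1$ into $J'$ converges $q$-adically in each degree in $\Lambda$. Letting $\bar\beta$ tend to infinity in $J_\beta=\sum_\nu J'_\nu/(q)_{\beta-\nu}$, we deduce from Proposition~\ref{limit} that
$$Z/J^0=e(\Lambda)\prod_{n\geq1,\ \al\in R_+}(1-q^nt^\al)\cdot(J'/J^0)\big|_{Q_0=\Lambda,\ Q_1=\ldots=Q_r=1}.$$
By Lemma~\ref{poles}(a), the coefficients of $J'/J^0$ expand in $\BC[\kappa]_{(\kappa-1)}[T][[q]]$. Therefore so do the coefficients of $Z/J^0$, and these rational functions have no pole along $\kappa=1$.

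Thus $\Psi$ exists, and $\log Z-S$ is regular along $\kappa=1$. In particular, $\log Z$ has at most a simple pole along $\kappa=1$, and by symmetry along $q=1$. Lemma~\ref{poles}(b) completes the proof of (a). We have also shown that
\begin{equation}\label{h}
h|_{\kappa=1}=-\Lambda\partial_\Lambda\lim_{\eps_2\to0}\eps_2\log Z,\qquad\lim_{\eps_1,\eps_2\to0}\eps_1\eps_2S=\Fi.
\end{equation}
Consequently $h|_{\kappa=1}$ is $W$-invariant.

\subsection{}\label{centralizer}
For the rest of this section $\kappa=1$, and $\BK_1=\BC(T\times\BC^*)$ replaces $\BK$. Now $\Lambda$ commutes with $\gamma$. Let $U$ be the value of $\sJ\,J^0(P)^{-1}$ at $\kappa=1$. It differs from $V$ by a right factor in $\BK_1[[\Lambda]]$, so $\CT U=Ue^h\gamma$. For $f\in\BK_1[[\Lambda]]$ we set
$$H(f)=Uf(P)U^{-1}=Vf(P)V^{-1}=\sum_{\beta\geq0}Q^\beta H(f)_\beta(P).$$
These operators form the whole centralizer of $\CT$. Indeed, if a nonzero operator commutes with $e^h\gamma$, then its terms of lowest degree commute with $\gamma$, and so they involve only powers of $\Lambda$. We subtract the part lying in $\BK_1[[\Lambda]]$ and apply this remark to the remainder.

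Thus the centralizer is commutative. Since $\Psi$ is a $\BK_1[[\Lambda]]$-multiple of $U\cdot1$, we have $H(f)\Psi=f\Psi$. It remains to find series $f$ for which $H(f)$ is a polynomial.

For $\mu\in Y\otimes\mathbb R$, the degree $\deg_\mu$ of a Laurent polynomial on $T$ is the maximum of $\mu$ on its Newton polytope. We extend $\deg_\mu$ to quotients, and call a function {\em bounded} if $\deg_\mu\leq0$ for all $\mu$. Bounded functions form a ring, which is stable under the shifts $t\mapsto tq^\beta$.

\begin{lem}\label{bounded}
a) The poles of the coefficients of $U^{\pm1}$ lie on the hypersurfaces $q^n=1$ $(n>0)$ and $q^nt^\al=1$ $(n\in\BZ,\ \al\in R)$.

b) The coefficients of $U^{\pm1}$ and of $\gamma^{1/m}U^{\pm1}\gamma^{-1/m}$ are bounded.
\end{lem}

\begin{proof}
Part a) follows from Lemma~\ref{poles}(a). For b) we first keep $\kappa$ generic, and regard $q,\kappa$ as constants. By Theorem~\ref{equation} there are series $J^{(l)}$, $l\in\BZ/m\BZ$, with $J^{(0)}=J$ and $J^{(l)}=E_l\gamma^{1/m}J^{(l+1)}$. Put $g=\gamma_\beta^{1/m}$. We show by induction on $\beta$ that $J^{(l)}_\beta$ and $gJ^{(l)}_\beta$ are bounded. For $\beta\ne0$ the differences $b_l=J^{(l)}_\beta-gJ^{(l+1)}_\beta$ are bounded by the induction hypothesis, and
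$$J^{(l)}_\beta=\sum_{k=0}^{m-1}\frac{g^k}{1-g^m}\,b_{l+k}.$$
The claim follows because $g^k/(1-g^m)$ is bounded for $0\leq k\leq m$. These bounds persist after division by $J^0$. They persist after setting $\kappa=1$, which does not change the degrees of the denominators $1-q^nt^\al$. Finally, they are inherited by the inverse series.
\end{proof}

\subsection{}\label{resonant}
By a {\em divisor} we will mean an irreducible hypersurface $D\subset T\times\BC^*$ on which $q$ is not constant. We call $D$ {\em resonant} if it lies in $\{q^nt^\al=1\}$ for some $\al\in R$ and $n\ne0$. In this case we set $\nu_D=n\cha$; otherwise we set $\nu_D=0$. Given $f\in\BK_1[[\Lambda]]$, we define $\xi^D=\sum\xi^D_l\Lambda^l$ and $\eta^D=\sum\eta^D_l\Lambda^l$ in $\BK_1[[\Lambda]]$ by
\begin{equation}\label{interpolation}
f(tq^\nu)=\xi^D+\eta^D\gamma_\nu(t)e^{h(tq^\nu)},\qquad\nu\in\{0,\nu_D\},
\end{equation}
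with the convention that $\eta^D=0$ if $D$ is not resonant. We say that $f$ is {\em $k$-regular} if $\xi^D_l,\eta^D_l$ are regular along $D$ for all $D$ and all $l<k$. This depends only on $f$ modulo $\Lambda^k$.

\begin{lem}\label{blocks}
Let $f$ be $k$-regular. If $\beta\not\geq kc$, then $H(f)_\beta$ is regular along all divisors. The coefficient $H(f)_{kc}$ is regular along all divisors if and only if
\begin{equation}\label{almost}
\xi^D_k+\eta^D_k\gamma_\nu\ \text{ is regular along $D$, for all $D$ and }\nu\in\{0,\nu_D\}.
\end{equation}
\end{lem}

\begin{proof}
We write our operators as matrices in the basis $Q^\beta$, $\beta\in\hY$. They are triangular and invariant under the shift by $c$. The entry of $H(f)$ in position $(\nu+\beta,\nu)$ is $H(f)_\beta(tq^\nu)$. Fix $D$. The entries of $\CT$ are regular along $D$, and its diagonal entries are the $\gamma_\beta$. We partition $\hY$ into the blocks $\{\beta,\beta+\nu_{D'}\}+\BZ c$, where $D'=Dq^\beta$. We claim that there is a unitriangular matrix $C$, commuting with $\Lambda$ and regular along $D$, such that $\CT'=C^{-1}\CT C$ and $C^{-1}U$ are block diagonal.

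If $D$ lies in no hypersurface $q^nt^\al=1$, $n\in\BZ$, then by Lemma~\ref{bounded}(a) we may take $C=U$. Otherwise each $D'$ lies in such a hypersurface. The character $\gamma_\nu$ can be trivial on $D'$ only if $\bar\nu=l\cha$, where $l\in\BZ$ since coroots are primitive in $Y$. As $\gamma_{l\cha}=(q^lt^\al)^{l(\cha,\cha)/2}$, it is trivial exactly for $\bar\nu\in\{0,\nu_{D'}\}$. By (\ref{gamma}), $\gamma_\beta-\gamma_{\beta'}$ is therefore a unit along $D$ whenever $\beta,\beta'$ lie in different blocks. So the entries of $\CT$ outside the blocks can be removed one diagonal at a time, and this gives $C$. The matrix $C^{-1}U$ intertwines the block diagonal matrices $e^h\gamma$ and $\CT'$. So does its part outside the blocks. An entry of this part closest to the diagonal is annihilated by $\gamma_\beta-\gamma_{\beta'}$, so this part vanishes. The claim is proved.

By (\ref{interpolation}), $f(P)=\xi+\eta e^h\gamma$, where $\xi,\eta$ act on the block of $\beta$ as the scalars $\xi^{D'}(tq^\beta)$ and $\gamma_\beta^{-1}\eta^{D'}(tq^\beta)$ of $\BK_1[[\Lambda]]$. Hence
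$$H(f)=C(\xi+\eta\CT')C^{-1}.$$
The terms of $\xi,\eta$ of degree $<k$ in $\Lambda$ contribute a matrix regular along $D$. The other terms affect only the positions $(\nu+\beta,\nu)$ with $\beta\geq kc$. For $\beta=kc$ and $\nu\in\{0,\nu_D\}$ they contribute $\xi^D_k+\eta^D_k\gamma_\nu$.
\end{proof}

\begin{prop}\label{cancel}
Let $\chi\in\BC[T]^W$ have Newton polytope $\Pi$. Define $f=\sum f_k\Lambda^k$ as follows: $f_0=\chi$, and $f_k$ is the $W$-average of $-H(\sum_{l<k}f_l\Lambda^l)_{kc}$. Then $H(f)$ is a $\bk[[\Lambda]]$-linear combination of finitely many monomials $Q^\beta P^\lambda$ with $\beta\geq0$, $\lambda\in\Pi$.
\end{prop}

\begin{proof}
We show by induction that $f$ is $k$-regular for all $k$. There is nothing to check for $k=0$. Suppose that $f$ is $k$-regular. Then it satisfies (\ref{almost}). For $k=0$ this follows from Lemma~\ref{blocks}, since $H(f)_0=\chi$. For $k>0$, take first the value of $f_k$ before averaging. It makes $H(f)_{kc}$ vanish, so (\ref{almost}) holds for it. With $f_0,\ldots,f_{k-1}$ fixed, the values of $f_k$ satisfying (\ref{almost}) form an affine space. This space is $W$-stable, since $h$ and $f_0,\ldots,f_{k-1}$ are $W$-invariant. So it contains the average.

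If $D$ is not resonant, (\ref{almost}) is all we need. Let $\nu=\nu_D=n\cha\ne0$. The involution $\sigma(t)=s_\al(tq^\nu)$ fixes $D$ pointwise and inverts $q^nt^\al$, hence it inverts $\gamma_\nu$. Since $f$ and $h$ are $W$-invariant, (\ref{interpolation}) gives
$$\eta^D=\frac{f-\sigma^*f}{e^h-\gamma_\nu\sigma^*e^h},\qquad\text{whence}\qquad\sigma^*\eta^D=\gamma_\nu\eta^D.$$
Thus $(1-\gamma_\nu)\eta^D_k$ changes sign under $\sigma$. By (\ref{almost}) it is regular along $D$, so it vanishes on $D$. But $1-\gamma_\nu$ has a simple zero on $D$. Therefore $\eta^D_k$ is regular along $D$, and then so is $\xi^D_k$. This completes the induction.

By Lemma~\ref{blocks}, the coefficients of $H(f)$ lie in $\BC(q)[T]$. Conjugation by $V$ preserves regularity along $q=1$, so all $f_k$ are regular there, and the coefficients lie in $\bk[T]$.

By Lemma~\ref{bounded}(b) and induction, $\deg_\mu f_k\leq\deg_\mu\chi$ for all $k,\mu$. The same bound then holds for the coefficients of $H(f)$ and of $\gamma^{1/m}H(f)\gamma^{-1/m}$. So if $Q^\beta P^\lambda$ occurs in $H(f)$, both $\lambda$ and $\lambda+\bar\beta^*/m$ lie in $\Pi$. This leaves finitely many possibilities for $\lambda$ and $\bar\beta$.
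\end{proof}

\subsection{}
To finish the proof of Theorem~\ref{quantum}(b) we replace power series in $\Lambda$ by polynomials. Let $\cD_0$ be the algebra generated over $\BC(q)$ by the $Q_i$ and the $P^\lambda$. It is a Noetherian domain, hence an Ore domain. Conjugation by $e(X_{i,k})$ multiplies a monomial on the left by a rational function of $X_{i,k}$, and conjugation by $\gamma$ preserves $\cD_0$. So $\Ad\CT$ preserves the set of operators $M$ such that $NM\in\cD_0$ for some nonzero $N\in\cD_0$.

Let $M_1,\ldots,M_n$ be the monomials given by Proposition~\ref{cancel} for $\chi=\chi_k$. Choose $N\in\cD_0$, $N\ne0$, with $N(\CT M_l\CT^{-1}-M_l)\in\cD_0$ for all $l$. The condition that $\sum g_l(\Lambda)M_l$ commutes with $\CT$ is now a finite homogeneous linear system for the $g_l$, with coefficients in $\bk[\Lambda]$. Since $\bk[[\Lambda]]$ is flat over $\bk[\Lambda]$, the solution $H(f)$ is congruent modulo $\Lambda$ to a polynomial solution. We take this solution for $H_k$. The remaining assertions were proved in \ref{centralizer}. \qed

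\section{Abelian varieties and the prepotential}\label{classical}

\subsection{}\label{phase}
At $q=1$ the operators $P^\lambda,Q^\beta$ become commuting variables, and the commutator divided by $\eps_1$ becomes the Poisson bracket $\{P^\lambda,Q^\beta\}=\la\lambda,\beta\ra P^\lambda Q^\beta$. Conjugation by $\CT$ becomes the pullback $\tau^*$ by a birational Poisson map $\tau$. By (\ref{T}) it is composed of the substitutions
$$\Ad e(Q_i):\ P^\lambda\mapsto P^\lambda(1-Q_i)^{-\la\lambda,\cha_i\ra},\qquad
\Ad\gamma^{1/m}:\ Q^\beta\mapsto Q^\beta P^{\beta^*/m}.$$

Let $\check T=\on{Hom}(Y,\BC^*)$, and let $\check T_\Lambda=\{Q\in\on{Hom}(\hY,\BC^*):Q^c=\Lambda\}$, a $\check T$-torsor. For $\kappa=1$ the map $\tau$ acts on the symplectic variety $T\times\check T_\Lambda$, and $H=(H_1,\ldots,H_r)$ is a $\tau$-invariant integrable system on it.

Let $T^{\mathrm{reg}}\subset T$ be given by $t^\al\ne1$, $\al\in R$. On this set $W$ acts freely and $\chi=(\chi_1,\ldots,\chi_r)$ is \'etale. So for $a'\in T^{\mathrm{reg}}$ and small $Q_0,\ldots,Q_r$ the equation $H(P,Q)=\chi(a')$ has a unique solution $P$ close to $a'$. We define $\log a$ as the mean value of $\log P$ over an orbit of the maximal compact subgroup of $\check T$. Thus $2\pi\sqrt{-1}\log a$ is the vector of $A$-periods of the Liouville form $\la\log P,d\log Q\ra$. Since $a=a'(1+O(\Lambda))$, we may label the fiber $\{H=\chi(a')\}\subset T\times\check T_\Lambda$ by $a$. We denote it by $\CX_{a,\Lambda}$.

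Let $\partial_\beta$ be the invariant vector field on $T$ defined by $\bar\beta$. For $\mu\in Y$ we define $\Omega_\mu\in\check T$ in terms of (\ref{prepotential}) by
\begin{equation}\label{Omega}
\Omega_\mu^\beta=\exp(-\partial_\mu\partial_\beta F)=\Lambda^{(\mu,\beta)}\prod_{\al\in R}(1-a^\al)^{-\la\al,\mu\ra\la\al,\beta\ra}\exp(-\partial_\mu\partial_\beta\Fi),\qquad\beta\in Y.
\end{equation}
Here is the main result of the paper.

\begin{thm}\label{main}
Let $K\subset T^{\mathrm{reg}}$ be compact. The following holds for all $a\in K$ and all sufficiently small $\Lambda\ne0$.

a) The series $\partial_\mu\partial_\beta\Fi$ converge, and $A_{a,\Lambda}=\check T/\{\Omega_\mu:\mu\in Y\}$ is a principally polarized abelian variety.

b) $A_{a,\Lambda}$ is birational to an irreducible component of $\CX_{a,\Lambda}$. For general $(a,\Lambda)$ this component is the whole fiber.

c) On $A_{a,\Lambda}$ the Hamiltonian vector fields of $H_1,\ldots,H_r$ form a basis of the invariant vector fields, and $\tau$ is the translation by the point $\beta\mapsto\exp(-\partial_\beta\Lambda\partial_\Lambda F)$.
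\end{thm}

\subsection{}
We begin with formal action-angle variables. Until \ref{weyl} inclusive $\kappa$ is again generic, so that $P\in\hT$. Let $a,\varphi,\hat\varphi$ be the values at $q=1$ of $\Ad V(P)$, $\Ad V(Q)$, $\Ad\sJ(Q)$, and let $\bar S=\lim_{q\to1}\eps_1S$. The change of variables $(P,Q)\mapsto(a,\varphi)$ is a formal Hamiltonian flow, and its coefficients are regular along $\kappa=1$. By (\ref{intertwine}) and (\ref{V}),
\begin{equation}\label{linear}
\hat\varphi^\beta=\varphi^\beta\exp\partial_\beta\bar S(a,\Lambda),\qquad
\tau^*a=a,\qquad\tau^*\hat\varphi^\beta=a^{\beta^*}\hat\varphi^\beta.
\end{equation}
The last two equations determine $a/P$ and $\hat\varphi/Q$ as power series in $Q$ with constant term $1$, because $\beta^*\ne0$ for $\beta\ne0$.

\subsection{}\label{chart}
Next we sum these series in one of the variables. Fix $i\in I$; the letter $j$ will run over $I-\{i\}$. Put $\Delta_\al(b)=(1-b^\al)(1-b^{-\al})$. We introduce new variables $(b,\psi)$, with $\psi_i=\psi^{\cha_i}$, by
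\begin{equation}\label{rankone}
P^\lambda=b^\lambda(L_{-1}/L_0)^{\la\lambda,\cha_i\ra},\qquad Q^\beta=\psi^\beta L_0^{-\la\al_i,\beta\ra},\qquad
L_n=1+\frac{b^{n\al_i}\psi_i}{\Delta_{\al_i}(b)}.
\end{equation}
This substitution is invertible on power series. We have $L_{-1}L_1=L_0^2-\psi_i$, that is, $1-Q_i=L_{-1}L_1/L_0^2$. It follows that $\rho=\Ad(e(Q_i)\gamma^{1/m_i})$ acts by
$$\rho(b)=b,\qquad\rho(\psi^\beta)=b^{\beta^*/m_i}\psi^\beta,\qquad\rho(L_n)=L_{n+1}.$$
Let $V_i$ be obtained from $V$ by setting all $Q_j$ equal to $0$. It conjugates $\gamma$ into $(e(Q_i)\gamma^{1/m_i})^{m_i}$. By the same uniqueness as above, $(b,\psi)=\Ad V_i(P,Q)$ at $q=1$. In particular, (\ref{rankone}) is a formal Hamiltonian flow.

Define an involution $\sigma_i$ by
\begin{equation}\label{sigma}
\sigma_i^*b^\lambda=b^{s_i\lambda},\qquad\sigma_i^*\psi^\beta=\psi^{s_i\beta}\Delta_{\al_i}(b)^{\la\al_i,\beta\ra}.
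\end{equation}
It multiplies $L_n$ by $b^{-n\al_i}\Delta_{\al_i}(b)/\psi_i$. Hence it fixes $P$ and $Q$, and it preserves the bracket. It acts on the ring $\CB'_i=\BC(\hT)[\psi_i^{\pm1}][[\psi_j]]$, which contains $\CB_i=\BC(\hT)[\psi_i][[\psi_j]]$.

\begin{lem}\label{wall}
The components of $a/b$ and $\hat\varphi/\psi$ lie in $\CB_i$ and are congruent to $1$ modulo the $\psi_j$. The involution $\sigma_i$ acts on $(a,\hat\varphi)$ by the same formulas (\ref{sigma}) as on $(b,\psi)$.
\end{lem}

\begin{proof}
Move all the factors $e(X_{i,l})$ in (\ref{T}) to the right. Together with $\gamma$ they give $\rho^{m_i}$. The argument $X_{j,k}$ of any other factor gets conjugated by $e(X_{i,0})\cdots e(X_{i,n-1})$, where $n=\lceil km_i/m_j\rceil$. This conjugation equals $\rho^n\circ\Ad\gamma^{-n/m_i}$. Put $\vartheta=n-km_i/m_j\in[0,1)$ and $g=-\la\al_i,\cha_j\ra\geq0$. At $q=1$ the new argument is
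$$\widetilde X_{j,k}=\rho^n\big(Q_jP^{-\vartheta\cha_j^*/m_i}\big)=\psi_j\,b^{k\al_j}L_{n-1}^{\vartheta g}L_n^{(1-\vartheta)g}.$$
Here $\vartheta g=ng+k\la\al_j,\cha_i\ra$, so both exponents are nonnegative integers, and $\widetilde X_{j,k}\in\psi_j\CB_i$. Being a rational function of $P,Q$, it is fixed by $\sigma_i$.

Thus $\tau^*$ is composed of $\rho^{m_i}$ and of the flows $\exp\{-\Li_2(\widetilde X_{j,k}),\cdot\}$. So it acts on $\CB_i$ and on $\CB'_i$, and it commutes with $\sigma_i$. Up to terms of higher order in the $\psi_j$, it fixes $b$ and multiplies $\psi^\beta$ by $b^{\beta^*}$. Hence $\tau^*-1$ is bijective on the ideal generated by the $\psi_j$ in either ring. Taking logarithms, we see that the last two equations in (\ref{linear}) have a unique solution with $a/b$ and $\hat\varphi/\psi$ in $\CB'_i$ and congruent to $1$, and that this solution lies in $\CB_i$. By uniqueness among power series, it is our $(a,\hat\varphi)$. Finally, conjugating the map $(b,\psi)\mapsto(a,\hat\varphi)$ by $\sigma_i$ gives another solution in $\CB'_i$, hence the same one.
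\end{proof}

\subsection{}\label{weyl}
We let the affine Weyl group $\hW$ act by
$$w(a,\hat\varphi)=\big(wa,\,w(c_w(a)\hat\varphi)\big),\qquad
c_w(a)^\beta=\prod_{\al>0,\ w\al<0}\Delta_\al(a)^{-\la\al,\beta\ra}.$$
The product is over affine roots, and $(wa)^\lambda=a^{w^{-1}\lambda}$, $(w\hat\varphi)^\beta=\hat\varphi^{w^{-1}\beta}$. This is an action, because each factor is inverted when $\al$ is replaced by $-\al$. By Lemma~\ref{wall}, $s_i$ acts as $\sigma_i$.

In terms of $\varphi$ the action has the same form, with $c_w^\beta$ multiplied by $\exp\partial_\beta(\bar S-\bar S\circ w)$. By (\ref{h}), $\eps_2\bar S$ is regular at $\kappa=1$, and its value $\Fi$ there is $W$-invariant. So $\bar S-\bar S\circ w$ is regular at $\kappa=1$, and the action on $(a,\varphi)$ specializes to $\kappa=1$.

We compute this specialization for the translation $w:a\mapsto a\cdot\mu(\kappa)$, $\mu\in Y$. We have $w^{-1}\beta=\beta+(\mu,\beta)c$, which produces the factor $\Lambda^{(\mu,\beta)}$. If $\al\in R$ and $\la\al,\mu\ra>0$, then $w$ makes negative exactly $\la\al,\mu\ra$ positive affine roots with finite part $\al$, and there are no other inversions. So $c_w^\beta$ tends to the product over $R$ in (\ref{Omega}). Finally, $\bar S-\bar S\circ w$ tends to $-\partial_\mu\Fi$. We conclude that at $\kappa=1$ the translation acts by
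\begin{equation}\label{translation}
(a,\varphi)\mapsto(a,\Omega_\mu\varphi).
\end{equation}
Also, by (\ref{V}) and (\ref{h}), at $\kappa=1$ we have
\begin{equation}\label{tau}
\tau^*\varphi^\beta=\varphi^\beta\exp(-\partial_\beta\Lambda\partial_\Lambda F).
\end{equation}

From now on $\kappa=1$. Formulas (\ref{translation}) and (\ref{tau}) are not affected if we multiply $\varphi$ by a $\check T$-valued formal series $g(a,\Lambda)=1+O(\Lambda)$. Let $\Gamma_i\subset T\times\BC^I$ be the product of $T^{\mathrm{reg}}$ and the $i$-th coordinate axis.

\begin{lem}\label{convergence}
After such a change of $\varphi$, for every $i$ the map $(b,\psi)\mapsto(a,\varphi)$ converges in a neighborhood of $\Gamma_i$. The variable $a$ is the one defined in \ref{phase}.
\end{lem}

\begin{proof}
By \ref{centralizer}, $H$ is a formal function of $a$ and $\Lambda$, equal to $\chi(a)$ at $\Lambda=0$. So $H=\chi(a')$ for a formal series $a'=a(1+O(\Lambda))$. By Lemma~\ref{wall}, the coefficients of $H$ with respect to the $\psi_j$ are polynomials in $\psi_i$. By (\ref{rankone}), only finitely many of them are nonzero, and they are regular for $b\in T^{\mathrm{reg}}$. Thus $H$ is holomorphic on $T^{\mathrm{reg}}\times\BC^I$, and $H=\chi(b)$ on $\Gamma_i$. By the implicit function theorem, $\log(b/a')$ is a convergent series in $(a',\psi)$ near $\Gamma_i$.

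Our change of variables is a composition of Hamiltonian flows. So for constant $\Lambda$ the form $\la\log(b/a),d\log\psi\ra+\la\log(\varphi/\psi),d\log a\ra$ is the differential of a generating function $\sum_{\beta>0}u_\beta(a)\psi^\beta$. That is,
\begin{equation}\label{generating}
\log(b/a)=\sum_\beta u_\beta(a)\psi^\beta\,\bar\beta,\qquad\log(\varphi/\psi)=\sum_\beta\psi^\beta\,du_\beta(a).
\end{equation}
The first sum contains no pure powers of $\Lambda$. So $\log(a/a')$ is the part of $\log(b/a')$ consisting of such powers, and it converges. Then $\log(b/a)$ converges as a series in $(a,\psi)$ near $\Gamma_i$. Hence so does $\sum_{\bar\beta\ne0}u_\beta\psi^\beta$, together with its derivatives. Dropping the terms with $\bar\beta=0$ from the second sum, we find $g_i(a,\Lambda)$ such that $g_i\varphi$ converges near $\Gamma_i$.

In particular, all the $g_i\varphi$ converge near $Q=0$, so the ratios $g_i/g_0$ converge. Thus $g_0\varphi$ serves for all $i$. The first formula (\ref{generating}) holds also with $(P,Q)$ in place of $(b,\psi)$, for another generating function. It shows that $\log a$ is the mean value of $\log P$.
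\end{proof}

\subsection{}
We prove Theorem~\ref{main}(a). We may assume that $K$ is $W$-stable. The reflection $s_i$ acts by $(a,\varphi)\mapsto(s_ia,s_i(c_i\varphi))$ for some formal series $c_i(a,\Lambda)$. This series converges, because $\sigma_i$ and the map of Lemma~\ref{convergence} are holomorphic near $\Gamma_i\cap\{\psi_i\ne0\}$. So for small $\Lambda$ the group $\hW$ acts on $K\times\check T_\Lambda$. By (\ref{translation}) the series $\partial_\mu\partial_\beta\Fi$ converge. The pairing $\Omega_\mu^\beta$ is symmetric, and
$$-\log|\Omega_\mu^\beta|=-(\mu,\beta)\log|\Lambda|+O(1)$$
is positive definite for small $\Lambda$. These are the Riemann conditions, and (a) follows.

\subsection{}
Inverting the maps of Lemma~\ref{convergence} and using (\ref{rankone}), we get a map $\Phi(a,\varphi)=(P,Q)$ which is meromorphic near $\bigcup_i\Gamma_i$. Choose $C$ large, then $\epsilon$ small, and then $\Lambda$ small. Put
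$$\CV=\{\varphi\in\check T_\Lambda:|\varphi_k|<\epsilon\ \ \forall k\in I\},\qquad
\CV_i=\{\varphi\in\check T_\Lambda:|\varphi_i|<C,\ |\varphi_j|<\epsilon\ \ \forall j\ne i\}.$$
Then $\Phi$ is holomorphic and injective on $K\times\CV$, and $\Phi_a=\Phi(a,\cdot)$ is meromorphic on each $\CV_i$. Since $\sigma_i$ fixes $P,Q$, we have $\Phi\circ s_i=\Phi$ near the points with $|\varphi_i|=1$ and all $\varphi_j$ sufficiently small. These points and their images under $s_i$ lie in $K\times\CV_i$.

We now continue $\Phi_a$ to the whole torus. Call an open subset of $\check T_\Lambda$ a (convex) {\em tube} if it is the preimage of a (convex) domain under $\varphi\mapsto\log|\varphi|$. A meromorphic function on a domain in a Stein manifold extends to the envelope of holomorphy \cite{ks}, and the envelope of a tube is the tube over the convex hull. Also, the intersection of two convex tubes is connected. Hence there is a largest convex tube $\CV(a)\supset\CV$ to which $\Phi_a$ extends meromorphically. It contains all the $\CV_i$.

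The map $\Phi\circ s_i(a,\cdot)$ is meromorphic on the preimage of $\CV(s_ia)$, which is a convex tube. It agrees with $\Phi_a$ on a nonempty open set, hence on the whole intersection of this tube with $\CV(a)$. By maximality this tube lies in $\CV(a)$. So the family of the $\CV(a)$ is $\hW$-stable, and $\Phi$ is $\hW$-invariant. In particular, $\CV(a)$ is stable under all $\Omega_\mu$. Being convex, it equals $\check T_\Lambda$.

After a choice of origin in $\check T_\Lambda$, we have obtained a meromorphic, hence rational, map
$$\Phi_a:\ A_{a,\Lambda}\dashrightarrow\CX_{a,\Lambda}.$$
The closure of its image is the component containing $\Phi_a(\CV)$, along which the fiber is smooth of dimension $r$. The variables $(a,\varphi)$ are canonical, and $H$ is an \'etale function of $a$ for fixed $\Lambda$. So $\Phi_a$ takes a basis of the invariant vector fields to the Hamiltonian vector fields of the $H_k$. By (\ref{tau}) it intertwines the stated translation with $\tau$. Thus (c) will follow from (b).

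\subsection{}
We show that $\Phi_a$ is birational onto its image. Suppose that $\Phi_a$ is regular at $\varphi$ and $g\varphi$, where $g\in\check T$, and takes the same value at these points. Following the Hamiltonian flows, we see that $\Phi_a$ is invariant under translation by $g$. We have to prove that $g=\Omega_\mu$ for some $\mu$.

Use $\log|\varphi|/\log|\Lambda|$ as a coordinate on the base of the tubes. As $\Lambda\to0$, the base of $\CV$ exhausts the fundamental alcove, and each $w\in\hW$ acts by an affine map which tends to the standard one. Modulo the $\Omega_\mu$, we may assume that $\log|g|/\log|\Lambda|$ lies in a fixed compact set. Every translate of the fundamental alcove meets some open alcove. So by compactness, if $\Lambda$ is small enough, there are $\varphi'\in\CV$ and $w\in\hW$ with $w(a,g\varphi')\in K\times\CV$.

Now $\Phi(w(a,g\varphi'))=\Phi(a,\varphi')$, and injectivity on $K\times\CV$ gives $w(a,g\varphi')=(a,\varphi')$. Since $W$ acts freely on $T^{\mathrm{reg}}$, the element $w$ is a translation. By (\ref{translation}), $g$ is one of the $\Omega_\mu$.

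\subsection{}
It remains to see that a general fiber has no other components. No component of a general fiber lies in the hypersurface $\det(\partial H/\partial\log P)=0$. So every component is generically finite and dominant over $\check T_\Lambda$. Our component contains $\Phi_{wa}(\CV)$ for all $w\in W$, so its degree over $\check T_\Lambda$ is at least $|W|$.

On the other hand, by Bernstein's theorem \cite{ber} the number of isolated solutions $P$ of $H(P,Q)=u$ is at most the mixed volume of $\Pi_1,\ldots,\Pi_r$, and this bound is attained by any system whose facial systems have no solutions in $T$. The system $\chi(P)=u$ has this property. Indeed, a nonzero direction $\mu$ may be assumed dominant. If $\la\al_k,\mu\ra>0$, then the $\mu$-leading part of $\chi_k-u_k$ is the monomial of the highest weight, which has no zeros. So the mixed volume is the degree $|W|$ of $\chi$, and there are no other components. This proves Theorem~\ref{main}. \qed

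\subsection{Examples and further remarks}
By (\ref{tau}), every $\tau$-invariant Laurent polynomial is a function of $a$ and $\Lambda$, so it is constant on the general fibers. Thus the fibration of Theorem~\ref{main} depends only on the explicit map $\tau$, and not on the choice of the $H_k$.

For $G=SL_n$ one may take $H_1=\sum_{k\in\BZ/n\BZ}P_k(1-Q_{k-1})$, where the $P_k$ correspond to the weights of the standard representation. This is the periodic version of the operator of Givental and Lee \cite{gl}. For $G_2$ and $F_4$ a direct substitution, which is not used above, shows that the function
$$\sum_{\al\in R\ \mathrm{short}}P^\al\prod_{i\in I}(1-Q_i)^{\max(0,-\la\al,\cha_i\ra)}+p(Q)$$
is $\tau$-invariant. Here, in Bourbaki's numbering, $p=1-2Q_1+Q_1Q_2$ for $G_2$, and $p=2-2Q_3-2Q_4+Q_2Q_3+Q_3Q_4$ for $F_4$.

We have described the Seiberg-Witten geometry by its abelian varieties, and we have not compared it with the spectral curves of \cite{bi}, \cite{bo}, \cite{ll}. It would be interesting to find a Lax representation of $\tau$, and with it a Seiberg-Witten curve for $F_4$.

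\begin{thebibliography}{99}

\bibitem{ber} D.~N.~Bernstein, {\em The number of roots of a system of equations}, Funct. Anal. Appl. {\bf 9} (1975).

\bibitem{bi} A.~Brandhuber, N.~Itzhaki, J.~Sonnenschein, S.~Theisen, S.~Yankielowicz, {\em On the M-theory approach to (compactified) 5D field theories}, Phys. Lett. B {\bf 415} (1997).

\bibitem{b} A.~Braverman, {\em Instanton counting via affine Lie algebras I: Equivariant $J$-functions of (affine) flag manifolds and Whittaker vectors}, arXiv:math/0401409.

\bibitem{bdf} A.~Braverman, G.~Dobrovolska, M.~Finkelberg, {\em Gaiotto-Witten superpotential and Whittaker D-modules on monopoles}, Adv. Math. {\bf 300} (2016).

\bibitem{be} A.~Braverman, P.~Etingof, {\em Instanton counting via affine Lie algebras II: From Whittaker vectors to the Seiberg-Witten prepotential}, Progr. Math. {\bf 243} (2006).

\bibitem{bf1} A.~Braverman, M.~Finkelberg, {\em Finite difference quantum Toda lattice via equivariant $K$-theory}, Transform. Groups {\bf 10} (2005).

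\bibitem{bf2} A.~Braverman, M.~Finkelberg, {\em Semi-infinite Schubert varieties and quantum $K$-theory of flag manifolds}, J. Amer. Math. Soc. {\bf 27} (2014), arXiv:1111.2266.

\bibitem{bfg} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, {\em Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf 244} (2006), arXiv:math/0301176.

\bibitem{bfk} A.~Braverman, M.~Finkelberg, D.~Kazhdan, {\em Affine Gindikin-Karpelevich formula via Uhlenbeck spaces}, arXiv:0912.5132.

\bibitem{bfn} A.~Braverman, M.~Finkelberg, H.~Nakajima, {\em Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. {\bf 23} (2019).

\bibitem{bo} A.~Brini, K.~Osuga, {\em Five-dimensional gauge theories and the local B-model}, arXiv:2110.11638.

\bibitem{cf} S.~Cremonesi, G.~Ferlito, A.~Hanany, N.~Mekareeya, {\em Coulomb branch and the moduli space of instantons}, JHEP {\bf 12} (2014).

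\bibitem{dk1} P.~Di Francesco, R.~Kedem, {\em Macdonald duality and the proof of the quantum $Q$-system conjecture}, arXiv:2112.09798.

\bibitem{dk2} P.~Di Francesco, R.~Kedem, {\em The non-stationary $\widehat{\mathfrak{gl}}_N$ affine Laumon function and its difference equation}, arXiv:2611.17719.

\bibitem{ff} B.~Feigin, E.~Feigin, M.~Jimbo, T.~Miwa, E.~Mukhin, {\em Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian}, Lett. Math. Phys. {\bf 88} (2009).

\bibitem{fr} M.~Finkelberg, L.~Rybnikov, {\em Quantization of Drinfeld Zastava in type $A$}, J. Eur. Math. Soc. {\bf 16} (2014).

\bibitem{gl} A.~Givental, Y.-P.~Lee, {\em Quantum $K$-theory on flag manifolds, finite-difference Toda lattices and quantum groups}, Invent. Math. {\bf 151} (2003).

\bibitem{gny} L.~G\"ottsche, H.~Nakajima, K.~Yoshioka, {\em $K$-theoretic Donaldson invariants via instanton counting}, Pure Appl. Math. Q. {\bf 5} (2009).

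\bibitem{ks} J.~Kajiwara, E.~Sakai, {\em Generalization of Levi-Oka's theorem concerning meromorphic functions}, Nagoya Math. J. {\bf 29} (1967).

\bibitem{ll} K.~Lee, N.~Lee, {\em Dimers for relativistic Toda models with reflective boundaries}, arXiv:2510.01768.

\bibitem{nw} H.~Nakajima, A.~Weekes, {\em Coulomb branches of quiver gauge theories with symmetrizers}, J. Eur. Math. Soc. {\bf 25} (2023), arXiv:1907.06552.

\bibitem{ny} H.~Nakajima, K.~Yoshioka, {\em Instanton counting on blowup II: $K$-theoretic partition function}, Transform. Groups {\bf 10} (2005).

\bibitem{n1} N.~Nekrasov, {\em Five dimensional gauge theories and relativistic integrable systems}, Nucl. Phys. B {\bf 531} (1998).

\bibitem{n2} N.~Nekrasov, {\em Seiberg-Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. {\bf 7} (2003).

\bibitem{no} N.~Nekrasov, A.~Okounkov, {\em Seiberg-Witten theory and random partitions}, Progr. Math. {\bf 244} (2006).

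\bibitem{ns} N.~Nekrasov, S.~Shatashvili, {\em Quantization of integrable systems and four dimensional gauge theories}, arXiv:0908.4052.

\bibitem{sh} J.~Shiraishi, {\em Affine screening operators, affine Laumon spaces and conjectures concerning non-stationary Ruijsenaars functions}, J. Integrable Syst. {\bf 4} (2019).

\end{thebibliography}

\end{document}
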